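\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Nset}{\mathbb{N}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\reach}{\xrightarrow{*}}

\title{Tight State Lower Bounds for Fast Termination\\ of Population Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Population protocols describe large groups of anonymous agents that change their states in random pairwise meetings. A protocol \emph{converges} when the agents settle on the right answer, and it \emph{stabilizes} when no sequence of meetings can change that answer any more. We determine how many states are needed to do either quickly.

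We prove that an $s$-state majority protocol that is correct for populations of $n/2$ to $n$ agents needs parallel time $n/(2^s\log n)^{\calO(1)}$ to stabilize, even with leaders. Hence time $n^{1-\varepsilon}$ requires $\Omega(\log n)$ states. This was known only under an assumption called output dominance, and it confirms a conjecture of Alistarh, Aspnes and Gelashvili. We also prove that an always-correct leaderless protocol for majority or leader election needs time $n^{2^{-\calO(s)}}/2^{\calO(s)}$ to converge. Hence polylogarithmic convergence requires $\Omega(\log\log n)$ states, and is impossible with constantly many. This answers a question of Kosowski and Uzna\'nski. Both state bounds are matched by known protocols, and both lower bounds extend to every semilinear predicate that is not eventually constant.
\end{abstract}

\section{Introduction}

A population protocol is run by $n$ indistinguishable agents, each of which stores one of $s$ states \cite{AADFP06}. In every step two agents are drawn at random and update their states according to a fixed table. The model is used for sensor networks and for well-mixed chemical systems, where each state is a species that has to be engineered. The two resources of interest are therefore the number of states and the \emph{parallel time}, which is the number of steps divided by $n$.

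The agents compute by agreeing on an output. In the \emph{majority} problem they start in state $A$ or $B$, and must find out which was more frequent. In \emph{leader election} they start in the same state, and exactly one of them must end up marked. There are two standard ways to say when such a computation is over. A run has \emph{converged} once its output is right and in fact never changes again. It has \emph{stabilized} once a change has become impossible.

Blondin, Esparza and Ku\v{c}era \cite{BEK18} compute upper bounds on the expected stabilization time of a given protocol, and name lower bounds as a direction that needs other techniques. We study lower bounds that hold for \emph{all} protocols with a given number of states. Two central questions of this kind have been open since 2018.

The first concerns stabilization. Majority can be stabilized in polylogarithmic time with $\calO(\log n)$ states \cite{AAG18,DEGSSU21}, while the general lower bound is only $\Omega(\log\log n)$ \cite{AAEGR17}. Alistarh, Aspnes and Gelashvili \cite{AAG18} proved an $\Omega(\log n)$ bound under \emph{output dominance}. This assumption says that changing the counts of the states present in a stable configuration cannot lead to the opposite decision. They conjectured that it can be removed, and the problem is raised again in \cite{DES21}.

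The second concerns convergence, to which these lower bounds do not apply. Kosowski and Uzna\'nski \cite{KU18} gave always-correct leaderless protocols that converge in time $\calO(n^\varepsilon)$ with constantly many states, or in polylogarithmic time with $\calO(\log\log n)$ states. They asked whether constantly many states suffice for polylogarithmic time.

This paper settles both questions. Theorem~\ref{thm-stab} proves the $\Omega(\log n)$ bound without output dominance, for every time bound $n^{1-\varepsilon}$. It only requires the protocol to remain correct on populations down to half the size. Theorem~\ref{thm-conv} shows that every always-correct, constant-state, leaderless protocol for majority or leader election needs polynomial time to converge, and that polylogarithmic time needs $\Omega(\log\log n)$ states. Table~\ref{tab} shows the resulting picture.

\begin{table}[ht]
\centering
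\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Requirement} & \textbf{States} & \textbf{Upper bound} & \textbf{Lower bound}\\
\hline
convergence, small error allowed & $\Theta(1)$ & \cite{KU18} & \\
convergence, always correct, one leader & $\Theta(1)$ & \cite{AAE08} & \\
convergence, always correct, no leader & $\Theta(\log\log n)$ & \cite{KU18,BEFKKR21} & Theorem~\ref{thm-conv}\\
stabilization, with or without leaders & $\Theta(\log n)$ & \cite{AAG18,DEGSSU21} & Theorem~\ref{thm-stab}\\
\hline
\end{tabular}
\caption{States needed to compute majority in polylogarithmic time.}
\label{tab}
\end{table}

Earlier arguments for stabilization \emph{add} agents to a stable configuration, and must then show that it keeps its output. This is where output dominance is used. We \emph{remove} agents instead, which is always safe. From one fast execution we build an execution of a smaller population, with the opposite answer, that ends below the original stable configuration. For convergence, we show that a converged run soon concentrates on a set of states that is closed under the transitions, and that nearby inputs can be steered entirely into this set.

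\paragraph{Related work.}
Doty and Soloveichik \cite{DS18} proved that constant-state leader election needs linear time to stabilize. Belleville \textit{et al}.\ \cite{BDS17} extended this to the predicates that are not eventually constant, and Alistarh \textit{et al}.\ \cite{AAEGR17} proved near-linear bounds for up to $\frac12\log\log n$ states. The closest result to Theorem~\ref{thm-stab} is that of \cite{AAG18}, which also allows leaders. Besides output dominance it assumes that the protocol is correct and fast on all smaller populations, down to a constant size. Leader election stabilizes in polylogarithmic time with $\calO(\log\log n)$ states \cite{GS18}, so Theorem~\ref{thm-conv} shows that for this task convergence is no cheaper. We know of no earlier polynomial lower bound on convergence time that holds for all constant-state protocols.

Several of our tools come from this literature. Lemma~\ref{lem-drain} is a variant of the transition ordering lemma of Chen \textit{et al}.\ \cite{CCDS17} and of its suffix version in \cite{AAG18}. Adding and omitting the transitions it provides is the surgery of \cite{DS18}. Lemma~\ref{lem-growth} is a quantitative form of an argument of Doty \cite{Doty14,AAEGR17}. We also use Esparza's theorem on communication-free nets \cite{Esp97}, tree pruning as in Parikh's theorem, and the straight-line scheduling known from continuous Petri nets \cite{FH15}.

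\paragraph{Structure of the paper.}
Section~\ref{sec-prelim} fixes the model. Section~\ref{sec-drains} extracts from a fast execution the transitions that both proofs rely on. Section~\ref{sec-stab} bounds the stabilization time and Section~\ref{sec-conv} the convergence time. Section~\ref{sec-concl} concludes. Routine proofs are given in the appendix.

\section{Population protocols}
\label{sec-prelim}

We identify multisets with vectors over $\Nset$. We write $|v|$ for the $\ell_1$-norm of $v$, $\supp v$ for its support, and $\one_q$ for a unit vector. For $D\subseteq Q$, the sets $\Nset^D$ and $\Zset^D$ consist of the vectors supported on $D$. Logarithms are binary.

\begin{definition}
A \emph{population protocol} $\calP=(Q,T,\Sigma,L,O)$ consists of
\begin{itemize}
\item a set $Q$ of $s\ge2$ \emph{states};
\item a set $T$ of \emph{transitions} $pp'\mapsto qq'$ between unordered pairs of states, with at least one, possibly idle, for each left-hand side;
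\item a set $\Sigma\subseteq Q$ of \emph{input states} and a multiset $L\in\Nset^Q$ of \emph{leaders};
\item an \emph{output function} $O:Q\to\{0,1\}$.
\end{itemize}
The protocol is \emph{leaderless} if $L=0$.
\end{definition}

We call $p,p'$ the \emph{reactants} of a transition and $q,q'$ its \emph{products}. Note that $|T|\le s^4$. Let $M$ be the $Q\times T$ matrix whose column for this transition is $\one_q+\one_{q'}-\one_p-\one_{p'}$.

\subsection{Executing population protocols}

A \emph{configuration} is a vector $c\in\Nset^Q$, and $c(q)$ is the \emph{count} of $q$. A \emph{step} selects two distinct agents uniformly at random and fires a uniformly chosen transition that has their states as reactants.\footnote{The proofs apply unchanged to protocols whose rules depend on the order of the two agents.} We write $c\reach c'$ if $c'$ is reachable from $c$. Reachability is additive: $c\reach c'$ implies $c+d\reach c'+d$.

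In an \emph{execution} $C_0,\dots,C_\ell$, step $t$ leads from $C_t$ to $C_{t+1}$. We say that $C_t$ is the configuration at \emph{moment} $t$. The counts of the reactants of step $t$ are always taken in $C_t$. If $\pi_t\in\Nset^T$ counts the transitions fired before moment $t$, then $C_t=C_0+M\pi_t$.

\subsection{Computable predicates, stabilization and convergence}

A configuration is \emph{stable with output $i$} if in every configuration reachable from it all agents have output $i$. By additivity, if $o$ is stable and $0\ne o'\le o$, then $o'$ is stable with the same output.

Let $\varphi:\Nset^\Sigma\to\{0,1\}$ be a predicate. The protocol is \emph{correct} on an input $x\in\Nset^\Sigma$ if a run from $x+L$ almost surely reaches a stable configuration with output $\varphi(x)$. Since the run is a finite Markov chain, this is the same as converging to $\varphi(x)$ with probability one. In particular, no stable configuration with the other output is reachable. For leader election there is one input state, and almost surely exactly one agent must have output $1$ from some moment on.

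A run with $n$ agents, leaders included, \emph{stabilizes within time $\theta$} if it is stable after at most $\theta n$ steps. It \emph{converges within time $\theta$} if its output is right at every moment $t\ge\theta n$. Our lower bounds apply to every protocol that meets the time bound with probability at least $1/2$. By Markov's inequality they also bound the expected time.

The predicates computable for all population sizes are the semilinear ones \cite{AAER07}. Following \cite{BDS17}, $\varphi$ is \emph{eventually constant} if, for some $k$, it is constant on the inputs whose coordinates are all at least $k$. Majority, equality and parity are not eventually constant.

\begin{lemma}
\label{lem-ray}
If $\varphi$ is semilinear and not eventually constant, then there are $a,e,z\in\Nset^\Sigma$ with $\supp a=\Sigma$ and $|z|=1$ such that $\varphi(Na+e)\neq\varphi(N'a+e+z)$ for all $N,N'\in\Nset$.
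\end{lemma}

For majority one may also take $a=\one_A+\one_B$, $e=\one_A$ and $z=2\cdot\one_B$, so the treatment of ties is irrelevant.

\subsection{Running examples}

\begin{example}
\label{exa-four}
The four-state majority protocol \cite{DV12,BEK18} has the transitions $AB\mapsto ab$, $Ab\mapsto Aa$, $Ba\mapsto Bb$ and $ba\mapsto bb$. If $A$ leads by one, the last $B$ has to meet one of the last two $A$'s. This takes time $\Omega(n)$. A fast protocol must avoid such steps between two rare states.
\end{example}

\begin{example}
\label{exa-two}
Take the states $0,1,2$, the transitions $11\mapsto22$, $20\mapsto22$ and $21\mapsto22$, and give output $1$ to state $2$ only. A configuration with a single $1$ and otherwise only $0$'s is stable. One more agent in state $1$ reverses the decision, although that state was already present. Thresholds can be doubly exponential in $s$ \cite{Cze24}, so even a very frequent state may be close to one.
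\end{example}

\section{Drains of fast executions}
\label{sec-drains}

Suppose that a state is frequent at some moment and rare at the end. If rare agents seldom meet each other, then the last agents in this state must have been removed one by one, with the help of other states. We record the transitions that did so.

\begin{lemma}
\label{lem-drain}
Let $b\ge8$. Consider an execution ending in $o$ in which at most $b/8$ steps have two reactants of count below $b$. Let $U=\{q : o(q)\ge b/(4s)\}$. There are distinct states $d_1,\dots,d_r\notin U$ and transitions $\tau_i=d_ip_i\mapsto q_iq_i'$, called \emph{drains}, such that
\begin{enumerate}
\item[(a)] $p_i,q_i,q_i'\in U\cup\{d_1,\dots,d_{i-1}\}$;
\item[(b)] $\tau_i$ fires at least $b/(4s^4)$ times at moments when $d_i$ has count below $b$;
\item[(c)] $H=U\cup\{d_1,\dots,d_r\}$ contains every state whose count reaches $b$.
\end{enumerate}
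\end{lemma}

\begin{proof}
Suppose that some state outside $H'=U\cup\{d_1,\dots,d_{i-1}\}$ reaches count $b$. Let $\Phi$ be the number of agents outside $H'$. At the end $\Phi<b/4$. Consider the longest suffix of the execution throughout which $\Phi<b$. It starts with $\Phi\ge b-2$. Its steps with both reactants outside $H'$ lower $\Phi$ by at most $b/4$ in total. Any other step that lowers $\Phi$ has one reactant and no product outside $H'$, and lowers $\Phi$ by one. So there are at least $b/2-2\ge b/4$ such steps, and one transition accounts for at least $b/(4s^4)$ of them. Take it as $\tau_i$, and let $d_i$ be its reactant outside $H'$.
\end{proof}

In Example~\ref{exa-four}, the transition $AB\mapsto ab$ is not a drain when $A$ and $B$ both end up rare, because it removes them only in pairs. Drains can be used in two ways: we can fire them, or we can change how often they occur in a multiset of transitions.

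\begin{lemma}
\label{lem-use}
In the setting of Lemma~\ref{lem-drain}:
\begin{enumerate}
\item[(a)] For every $c\in\Nset^H$ there are a multiset $R$ over $\{p_1,\dots,p_r\}$ and $u\in\Nset^U$ such that $c+R\reach u$ and $|u|=|c|+|R|\le2^s|c|$.
\item[(b)] For every $\zeta\in\Zset^H$ there is $\xi\in\Zset^T$, supported on the drains, such that $\zeta+M\xi\in\Zset^U$ and $|\xi|,|\zeta+M\xi|\le3^s|\zeta|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Treat $d_r,\dots,d_1$ in this order. For (a), fire $\tau_i$ once for each agent in $d_i$, each time with a fresh agent in $p_i$. This empties $d_i$ for good and at most doubles the population. For (b), let $\xi(\tau_i)$ be the current entry at $d_i$ and add $\xi(\tau_i)$ times the column of $\tau_i$. This clears the entry for good and at most triples the norm.
\end{proof}

\section{Bounding the stabilization time}
\label{sec-stab}

\begin{theorem}
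\label{thm-stab}
For every semilinear predicate $\varphi$ that is not eventually constant there is $\kappa>0$ with the following property. Let $\calP$ have $s$ states and at most $2^s$ leaders. Suppose that on every input giving between $n/2$ and $n$ agents, $\calP$ is correct and stabilizes within time $\theta\ge1$ with probability at least $1/2$. Then
\[
\theta\ \ge\ \kappa\cdot\frac{n}{2^{200s}\log^{25}n}\,.
\]
In particular, $\theta\le n^{1-\varepsilon}$ implies $s\ge(\varepsilon/200-o(1))\log n$.
\end{theorem}

The theorem follows from a statement about a single initial configuration. Fix $a,e,z\in\Nset^Q$ with $a\neq0$ and $\supp z\subseteq\supp a$, and a configuration $C_0=Na+e$ of size $n$. Put
\[
w=|a|+|e|+|z|,\qquad W=64^s\,w^2\,\lceil\log n\rceil,\qquad K=W^6,\qquad\Lambda=W^{12}.
\]

\begin{proposition}
\label{prop-shrink}
Suppose that a run from $C_0$ stabilizes within time $\theta$ with probability at least $1/2$, where $1\le\theta\le n/W^{25}$. Then there are a stable configuration $o$ reachable from $C_0$, a number $N'$, and a configuration $o'\le o$ with $|o'|\ge2n/3$, such that $N'a+e+z\reach o'$.
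\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm-stab}]
Take $a,e,z$ from Lemma~\ref{lem-ray} and add the leaders to $e$. Then $W=\calO(2^{8s}\log n)$, with a constant depending only on $\varphi$. For small enough $\kappa$ the claim is trivial unless $n\ge4w$. So we may choose $N$ such that $n_0=|Na+e|$ lies in $[3n/4,n]$. If $\theta\le n_0/W^{25}$, apply the proposition to $Na+e$. The configuration $o'$ is stable with the same output as $o$, and its size lies in $[n/2,n]$. But it is reachable from an input on which $\varphi$ has the other value. This contradicts correctness.
\end{proof}

The rest of this section proves the proposition. We take a fast execution $\sigma$ and build a new one from three kinds of parts.
\begin{itemize}
\item A small \emph{skeleton} replays what the rare agents do in $\sigma$. Such agents may be impossible to eliminate, so we must not create more of them than $o$ has room for.
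\item Small \emph{blocks} imitate the bulk of $\sigma$. They absorb $z$ and supply what the skeleton consumes.
\item \emph{Loans} provide agents that are needed earlier than a block can supply them. Serving a loan may require further loans, but only of much more frequent states, so this process ends.
\end{itemize}

\subsection{Light steps and checkpoints}

A rare agent seldom meets another agent whose state is not frequent. We need this at all scales at once.

\begin{lemma}
\label{lem-regular}
There is an execution $\sigma=C_0,\dots,C_\ell$ ending in a stable configuration $o$ such that
\begin{itemize}
\item[$(*)$] for every real $\beta\ge1$, fewer than $\beta$ steps have one reactant of count below $\Lambda$ and the other of count below $\Lambda\beta$.
\end{itemize}
\end{lemma}

We fix this execution. By $(*)$ with $\beta=1$, every step has a reactant of count at least $\Lambda$. So Lemma~\ref{lem-drain} applies with $b=K$ and with $b=\Lambda$. Since $n\ge W^{25}$, we have $N\geq\Lambda$.

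\begin{definition}
A state is \emph{heavy at moment $t$} if it has count at least $K$ at some moment $t'\le t$. Step $t$ is \emph{light} if one of its reactants is not heavy at moment $t$. That reactant is the \emph{carrier} of the step. The other one, which has count at least $\Lambda$, is its \emph{partner}.
\end{definition}

The states heavy at moment $0$ are those of $\supp a$. For each transition $\tau$ and each integer $0\le i\le\log n$, consider the first light step that fires $\tau$ with a partner of count at least $2^i$, if there is one. We call these steps \emph{checkpoints}. There are at most $W$ of them.

\begin{lemma}
\label{lem-check}
Suppose that $\tau$ fires at least $\beta\ge1$ times before moment $t$, and that its reactant $q$ is not heavy at moment $t$. Then some checkpoint $t_\tau<t$ fires $\tau$ with carrier $q$ and with a partner of count at least $\Lambda\beta/2$.
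\end{lemma}

\begin{proof}
All firings of $\tau$ before moment $t$ are light with carrier $q$. By $(*)$, one of them has a partner of count at least $\Lambda\beta$. Take the checkpoint for $\tau$ and $i=\lfloor\log(\Lambda\beta)\rfloor$.
\end{proof}

\subsection{The skeleton}

The new execution will be organized by the moments $0,\dots,\ell$ of $\sigma$. At each moment it fires finitely many transitions, possibly none.

\begin{lemma}
\label{lem-skel}
There is a set of at most $W^4$ steps of $\sigma$, containing all checkpoints, with the following properties. The steps can be fired at their original moments, starting from $W^3a+e$, if a fresh partner is provided for each light one. Moreover:
\begin{enumerate}
\item[(a)] at every moment $t$, each state that is heavy at moment $t$ holds at least $2W^2$ agents;
\item[(b)] at the end, each state $q$ that never becomes heavy holds at most $o(q)$ agents.
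\end{enumerate}
\end{lemma}

We call these steps the \emph{skeleton}, and the agents in (a) the \emph{buffer}.

\begin{proof}
\emph{The forest.} Think of each step of $\sigma$ as consuming two tokens and creating two new ones. Attach each light step below its carrier token, and each token below the step that creates it. This gives a forest whose roots are the initial tokens and the steps that are not light. A leaf is a token that survives until $o$, or that is consumed when its state is heavy. The tokens of $Na$ are isolated leaves.

\emph{Marking.} Let $q_1,\dots,q_k$ be the states outside $\supp a$ that become heavy, at moments $t_1\le\dots\le t_k$. Select $m_j=3^{k-j}\cdot3W^2\le K$ tokens that are in state $q_j$ at moment $t_j$. These tokens are leaves. Mark all checkpoints and all steps that create a selected token. The number $\mu$ of marked steps is at most $W+\sum_jm_j\le W^3/4$. Keep only the trees that contain a marked step or are rooted in a token of $e$.

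\emph{Pruning.} Suppose that a token $v$ lies strictly below a token $u$ in the same state, and that every marked step below $u$ is also below $v$. Delete the steps that are below $u$ but not below $v$, and identify $u$ with $v$. In effect, $u$ waits and then does what $v$ did. Repeat this as long as possible. Marked steps and selected tokens survive, and every remaining leaf corresponds to a different original leaf in the same state. The skeleton consists of the remaining steps.

\emph{Size.} Call a step \emph{spinal} if the set of marked steps at or below it is nonempty. These sets form a laminar family, so there are at most $2\mu$ of them. The steps sharing one set lie on a path, and their carriers are in different states, since otherwise we could prune. Hence there are at most $2\mu(s+1)\le3s\mu$ spinal steps. Every other step lies below a token that has no marked step below it, and that is created by a spinal step or belongs to $e$. No state repeats on a path below such a token, so there are fewer than $2^s$ steps below it. The total is at most $3s\mu+(6s\mu+w)2^s\le W^4$.

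\emph{Firing.} A light step uses its carrier in the pruned forest and the provided partner. A root step has two heavy reactants, and takes them from the selected tokens or from $W^3a$. The states of $\supp a$ thus keep at least $W^3-2\mu\ge2W^2$ agents. The selected tokens of $q_j$ are present by moment $t_j$. A root step that consumes $q_j$ occurs at a moment $t\ge t_j$. Its tree therefore contains a checkpoint, or the creator of a selected token of some $q_i$ with $t_i>t$, and so with $i>j$. Hence $q_j$ keeps at least
\[
m_j-2W-2\sum_{i>j}m_i\ =\ 3W^2-2W\ \ge\ 2W^2
\]
agents. This proves that the steps can be fired, and it proves (a). A leaf whose state never becomes heavy is a token of $o$, which proves (b).
\end{proof}

\subsection{Blocks}

\begin{definition}
A \emph{block of rank $\beta$ at moment $t$} is a triple $(y,\rho,v)\in\Nset^Q\times\Nset^T\times\Nset^Q$ with $y+M\rho=v$ and $|\rho|\le W^2$ such that
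\begin{itemize}
\item $y$ and $v$ are supported on states that are heavy at moment $t$, and
\item every transition of $\rho$ fires at least $\beta$ times in $\sigma$ before moment $t$.
\end{itemize}
\end{definition}

A block only satisfies a linear equation. It may use transitions with a rare reactant that exists only during a short period of $\sigma$. We show that it can nevertheless be fired alongside the skeleton. We use the following result \cite[Theorem~3.1]{Esp97}.

\begin{quote}
Consider a Petri net with incidence matrix $M'$ in which every transition consumes exactly one token. Let $m$ be a marking and $\rho$ a multiset of transitions with $m+M'\rho\ge0$. Suppose that the input place of every transition of $\rho$ can be reached from a marked place along transitions of $\rho$. Then $\rho$ can be fired from $m$ in some order.
\end{quote}

A \emph{request} $(p,t')$ asks for one agent in state $p$ to be provided at moment $t'$.

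\begin{lemma}
\label{lem-block}
Let $(y,\rho,v)$ be a block of rank $\beta\ge1$ at moment $t$. There is a list of at most $|\rho|$ requests $(p,t')$, each with $t'<t$ and $C_{t'}(p)\ge\Lambda\beta/2$, with the following property. If the requests are met and $y$ is provided at moment $t$, then $\rho$ can be fired by moment $t$ without affecting the skeleton. It leaves $v$ together with one agent in state $p$ for each request $(p,t')$.
\end{lemma}

\begin{proof}
In this proof, heavy means heavy at moment $t$. Call a transition of $\rho$ \emph{light} if it has a non-heavy reactant. By Lemma~\ref{lem-check}, each light transition $\tau$ has a checkpoint $t_\tau<t$. Its other reactant $p$ is heavy, and we make $\rho(\tau)$ requests $(p,t_\tau)$. With these partners at hand, the light transitions form a net on the non-heavy states in which each transition consumes one token. Note that $M\rho$ vanishes on these states.

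Let $G$ be the graph on the carriers of light transitions, with an edge from the carrier of each light transition to each of its non-heavy products. A \emph{source} is a strongly connected component of $G$ that has no entering edge and contains no product of a non-light transition of $\rho$. We fire $\rho$ in three stages.

(i) For each source $S$, let $\rho_S$ be the part of $\rho$ with carriers in $S$. No other transition of $\rho$ touches $S$, so $M\rho_S$ vanishes on $S$. Consider the latest checkpoint $t_\tau$ with $\tau\in\supp\rho_S$. Just before the skeleton fires it, the skeleton has a carrier in $S$, and all partners for $\rho_S$ have been provided. By Esparza's theorem we can fire $\rho_S$ from this carrier. This restores the carrier, and we set the other products aside.

(ii) At moment $t$, fire the non-light transitions of $\rho$ using the buffer. They consume at most $2W^2$ agents of any state.

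(iii) Fire the remaining light transitions. To see that Esparza's theorem applies, let $q$ be one of their carriers. Take a component without entering edges from which $q$ is reachable in $G$. If it is not a source, it received a token in (ii). If it is a source, the path to $q$ leaves it along an edge whose head received a token in (i). In both cases the rest of the path avoids all sources. The linear condition holds because $M\rho$ vanishes on the non-heavy states.

The total effect is $M\rho=v-y$. So the buffer is restored, and $v$ and the requested agents remain.
\end{proof}

We obtain blocks by decomposing $\sigma$ into small solutions of its state equation, cut at a moment $t$.

\begin{lemma}
\label{lem-dec}
For every moment $t$, the vector $g^*=(N,1,\pi_t,C_t,\pi_\ell-\pi_t,o)$ is a sum $\sum_i\lambda_ig_i$ of at most $W$ terms. Here each $\lambda_i$ is a positive real, and each $g_i=(j,h,\rho,v,\rho',u)$ is a nonnegative integer vector with $|g_i|\le W$ and
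\[
ja+he+M\rho=v,\qquad v+M\rho'=u.
\]
\end{lemma}

Let $\beta\ge K$. We use two immediate consequences.
\begin{itemize}
\item[(D1)] Every coordinate of $g^*$ with value at least $W^2\beta$ is positive in some $g_i$ with $\lambda_i\ge\beta$.
\item[(D2)] If $\lambda_i\ge\beta$, every positive coordinate of $g_i$ has value at least $\beta$ in $g^*$. Hence $h=0$, and $(ja,\rho,v)$ and $(v,\rho',u)$ are blocks of rank $\beta$ at moments $t$ and $\ell$ respectively. Moreover, $o(q)\ge\beta$ for all $q\in\supp u$.
\end{itemize}
For $t=\ell$ we have $\rho'=0$ and $v=u$. Put $\beta_g=W^{8+2g}$ for $g\in\Nset$. The next lemma lets us absorb or supply a single agent exactly.

\begin{lemma}
\label{lem-repair}
Let $q$ be a state whose count reaches $\Lambda$. There are an \emph{absorbing} block $(ja+\one_q,\rho,u)$ and a \emph{supplying} block $(ja,\tilde\rho,\tilde u+\one_q)$, both of rank $\beta_0$ at moment $\ell$. The vectors $u$ and $\tilde u$ have norm at most $W^2$ and are supported on states with count at least $\beta_0$ in $o$.
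\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem-drain} with $b=\Lambda$. Every drain fires at least $W^{11}$ times, and every state of $U$ has count at least $W^{11}$ in $o$. By (D1) and (D2) for $t=\ell$, each of these at most $s$ coordinates is positive in a block of rank $\beta_0$. Let $(j^\circ a,\rho^\circ,u^\circ)$ be the sum of these blocks. Then $|\rho^\circ|,|u^\circ|\le sW$. Take $\xi$ from Lemma~\ref{lem-use}(b) for $\zeta=\pm\one_q$. The vectors
\[
3^s\rho^\circ+\xi\qquad\text{and}\qquad 3^su^\circ+\zeta+M\xi
\]
are nonnegative, have norm at most $3^s(sW+1)\le W^2$, and are supported within $\supp\rho^\circ$ and $\supp u^\circ$. With $j=3^sj^\circ$, the two signs give the two blocks.
\end{proof}

\subsection{Assembling the execution}

\begin{proof}[Proof of Proposition~\ref{prop-shrink}]
We start from $W^3a+e+z$ and draw further copies of $a$ whenever a block needs them. By additivity, this is the same as starting from $N'a+e+z$ for a suitable $N'$.

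\emph{The residue.} The skeleton starts with at most $W^4$ agents and receives at most $W^4$ partners. So it ends in a configuration $c+c'$ of size at most $2W^4$, where $c$ is the part on the states that become heavy. By Lemma~\ref{lem-skel}(b), $c'\le o$. Apply Lemmas~\ref{lem-drain} and~\ref{lem-use}(a) with $b=K$, and let $U=\{q:o(q)\ge K/(4s)\}$. We get $c+R\reach u_0\in\Nset^U$ with
\begin{equation}
\label{eq-res}
|R|\le2^{s+1}W^4,\qquad |u_0|+|c'|\le2^{s+1}W^4\le o(q)/8\quad\text{for all }q\in U.
\end{equation}
Every state of $R$ reaches count $\Lambda$, by Lemma~\ref{lem-drain}(b) and $(*)$.

\emph{Generation $0$.} Take an absorbing block for each agent of $z$. Take a supplying block for each agent of $R$ and for each partner used by the skeleton. These are at most $W^5$ blocks. We call their outputs $u$ and $\tilde u$ the \emph{deposits} of generation $0$.

\emph{Later generations.} The requests of generation $1$ are those made by the blocks of generation $0$, together with one request $(p,t)$ for each light step $t$ of the skeleton with partner $p$. There are at most $2W^7$ of them. We maintain that every request $(p,t)$ of generation $g$ satisfies $C_t(p)\ge W^2\beta_g$. For the skeleton this holds because $\Lambda=W^2\beta_1$. For the requests of a block of rank $\beta_{g-1}$ it holds because $\Lambda\beta_{g-1}/2\ge W^2\beta_g$.

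We serve such a request by a loan. By (D1) and (D2) there are blocks $(ja,\rho,v)$ at moment $t$ and $(v,\rho',u)$ at moment $\ell$, both of rank $\beta_g$, with $v(p)\ge1$. The first block \emph{opens} the loan: we hand out one agent in state $p$ and store the rest of $v$. Once an agent in state $p$ has been returned, the second block \emph{closes} the loan and leaves the deposit $u$, with $|u|\le W$. The two blocks make at most $W$ requests, which belong to generation $g+1$.

A generation with $\beta_g>n$ has no requests, so there are finitely many generations. Generation $g\ge1$ has at most $2W^{6+g}$ requests. Hence, for every $g\ge0$, the deposits of generation $g$ have total size at most $2W^{7+g}=2\beta_g/W^{1+g}$. They lie in states with count at least $\beta_g$ in $o$. So all deposits together are supported on $U$ and bounded by $(4/W)\,o$.

\emph{Padding.} Apply Lemma~\ref{lem-dec} with $t=\ell$ and put $f=4n/\Lambda\ge K$. For each term with $\lambda_i\ge f$, take $\lfloor3\lambda_i/4\rfloor$ copies of its block $(ja,\rho,u)$. These blocks make no requests, since $\Lambda f/2>n$. Their total output is supported on $U$ and bounded by $\frac34o$. Its size is at least $\frac34n-W^2f-W^2\ge\frac23n$.

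\emph{The schedule.} At each moment $t<\ell$ we do the following, in this order.
\begin{enumerate}
\item Complete the opening blocks of moment $t$. They depend only on requests and sources of earlier moments.
\item Fire the sources scheduled for moment $t$ by Lemma~\ref{lem-block}, for all blocks.
\item Fire step $t$ if it belongs to the skeleton.
\end{enumerate}
At moment $\ell$ we first complete the blocks of generation $0$. They absorb $z$, supply $R$, replace the partners used by the skeleton, and release the agents they requested. So all loans of generation $1$ are returned, and we close them. Now both blocks of each of these loans are complete, so all loans of generation $2$ are returned. We continue in this way through all generations. Then we fire the padding blocks. The buffer has been intact so far, and we finish with $c+R\reach u_0$.

The final configuration $o'$ consists of the padding output, the deposits, $u_0$ and $c'$. Outside $U$ it equals $c'$, which is at most $o$. On $U$ it is at most $(3/4+4/W+1/8)\,o\le o$, by \eqref{eq-res}. The padding alone gives $|o'|\ge2n/3$.
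\end{proof}

\section{Bounding the convergence time}
\label{sec-conv}

A converged run need not be stable, because a few agents may still be able to overturn the output. Fast always-correct protocols use such agents to switch to a slow backup computation. We show that, without leaders and with few states, all of these agents can be eliminated.

\begin{theorem}
\label{thm-conv}
For every semilinear predicate $\varphi$ that is not eventually constant there is $\kappa>0$ with the following property. Let $\calP$ be leaderless with $s$ states. Suppose that on every input with between $n/2$ and $n$ agents, $\calP$ is correct and converges within time $\theta\ge1$ with probability at least $1/2$. Then
\[
\theta\ \ge\ \kappa\cdot n^{1/(3\cdot12^s)}\,/\,2^{24s}.
\]
The same bound holds for leader election. For majority and leader election, the hypotheses are only needed for exactly $n$ agents.
\end{theorem}

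For constant $s$ the bound is $n^{\Omega(1)}$. For polylogarithmic $\theta$ it gives $s\ge(1-o(1))\log\log n/\log12$.

For the rest of this section, let $V=64^s$. A \emph{round} consists of $\nu=\lfloor n/8\rfloor$ steps. For $D\subseteq Q$, let $D^+$ be $D$ together with the products of all transitions whose reactants lie in $D$. We call $D$ \emph{closed} if $D^+=D$. No execution leaves $\Nset^D$ when $D$ is closed.

\begin{lemma}
\label{lem-growth}
Let $n^{-1/9}\le\alpha\le1/V$. Suppose that every state of $D$ has count at least $\alpha n$ in a configuration of size $n$. Then after one round, every state of $D^+$ has count at least $\alpha^3n$, except with probability $s\cdot\exp(-n^{1/3})$.
\end{lemma}

\begin{lemma}
\label{lem-fire}
Let $\rho\in\Nset^T$. If $c$ and $c+M\rho$ both have at least $2s^4+2$ agents in every state, then $c\reach c+M\rho$.
\end{lemma}

\begin{proposition}
\label{prop-closed}
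Let $\theta\ge1$ and $V^4\theta\le\Gamma\le n^{1/(3\cdot12^s)}$. Let $x$ be a configuration of size $n$ in which every occupied state has count at least $n/\Gamma$. Let $\mathcal{G}$ be a set of configurations such that, with probability at least $1/2$, a run from $x$ is in $\mathcal{G}$ at every moment $t\ge\theta n$. Then there are a closed set $D$ and $o\in\mathcal{G}$ such that
\begin{enumerate}
\item[(a)] $o(q)\ge n/\Gamma^{12^s}$ for all $q\in D$;
\item[(b)] every configuration $x'$ with $\supp x'\subseteq\supp x$ and $|x'-x|\le V^2$ can reach $\Nset^D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Restrict $Q$ to the smallest closed set containing $\supp x$, keeping $s$ as an upper bound on its size.

\emph{Choosing an execution.} Put $\delta_j=\Gamma^{-3^s4^j}$ and $t_j=s\lceil\theta n\rceil+j\nu$ for $0\le j\le s$. Let $D_j$ be the random set of states with count at least $\delta_jn$ at moment $t_j$. For $j<s$ put $b_j=\delta_j^3n$, and note that $b_j\ge n/\Gamma^{12^s}\ge n^{2/3}\ge V^8$. With positive probability, all of the following hold.
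\begin{enumerate}
\item After the first $s$ rounds, every state has count at least $\delta_0n$.
\item For each $j<s$, every state of $D_j^+$ has count at least $b_j$ at moment $t_{j+1}$.
\item For each $j<s$, at most $b_j/8$ of the first $t_s$ steps have two reactants of count below $b_j$.
\item The run is in $\mathcal{G}$ at the moments $t_0,\dots,t_s$.
\end{enumerate}
Item 1 follows from Lemma~\ref{lem-growth} with $\alpha=\Gamma^{-1},\Gamma^{-3},\dots,\Gamma^{-3^{s-1}}$, and item 2 from the same lemma with $\alpha=\delta_j$. All these values lie in $[n^{-1/12},1/V]$, and the total failure probability is at most $2s^2\exp(-n^{1/3})<1/4$. For item 3, a step has two reactants of count below $b_j$ with probability at most $(sb_j/n)^2$. Since $t_s\le2s\theta n$ and $b_j\le n/\Gamma$, the expected number of such steps is at most $2s^3b_j/V^4$. So item 3 fails with probability at most $16s^4/V^4<1/4$. Item 4 fails with probability at most $1/2$. Fix a run satisfying all four items.

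\emph{Finding the closed set.} The set $D_0$ is nonempty, and item 2 gives $D_j^+\subseteq D_{j+1}$. So $D_j=D_{j+1}$ for some $j<s$, and this set $D$ is closed. Cut the run at moment $t_{j+1}$. Let $o\in\mathcal G$ be its last configuration, let $\pi$ count its transitions, and put $b=b_j$. Write $o=o_D+\bar o$, with $o_D$ supported on $D$ and $\bar o$ on its complement. The states of $D$ have count at least $b$, which proves (a). The others have count below $\delta_jb\le b/V^4$. By items 1 and 3, Lemma~\ref{lem-drain} applies with $U=D$ and $H=Q$.

\emph{Building a buffer.} Suppose that $y$ can reach a configuration occupying all states of a set $S$ that is not closed. Then $3y$ can reach one that occupies $S$ and one more state: two copies provide the reactants, and the third preserves $S$. Start with one agent in each state of $\supp x$, iterate, and take $2s^4+2$ copies of the result. We obtain $y\reach c$, where $\supp y\subseteq\supp x$, $|y|\le V^2$, and $c$ has at least $2s^4+2$ agents in every state. By Lemma~\ref{lem-use}(a), $c+R\reach u\in\Nset^D$ for some $R$ with $|R|\le2^sV^2$.

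\emph{Steering into $D$.} Let $x'$ be as in (b). Then $x'\ge y$, since $n/\Gamma\ge V^8$. Put
\[
\zeta=x'-x-y-R+\bar o.
\]
We have $|\zeta|\le(2+2^s)V^2+sb/V^4\le(s+1)b/V^4$. Lemma~\ref{lem-use}(b) gives $\xi$ and $\zeta'=\zeta+M\xi\in\Zset^D$, both of norm at most $b/V^3\le b/(4s^4)$. So $\rho=\pi+\xi$ is nonnegative by Lemma~\ref{lem-drain}(b), and $o_D+\zeta'$ is nonnegative as well. Using $M\pi=o-x$ we get
\[
(x'-y)+M\rho\ =\ R+o_D+\zeta'.
\]
Therefore, with Lemma~\ref{lem-fire} for the middle part,
\[
x'\ \reach\ c+(x'-y)\ \reach\ c+R+o_D+\zeta'\ \reach\ u+o_D+\zeta'\ \in\ \Nset^D.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-conv}]
By the choice of $\kappa$ we may assume that $n$ exceeds a constant depending on $\varphi$. Take $a,e,z$ from Lemma~\ref{lem-ray}, and let $x=Na+e$ and $x'=x+z$, with $N$ maximal such that $|x'|\le n$. Then $|x|\ge n/2$, and every input state has count at least $|x|/(2|a|)$. Put $\Gamma=|x|^{1/(3\cdot12^s)}$, and suppose that $\theta\le\Gamma/(2|a|V^4)$. Proposition~\ref{prop-closed} applies, with $\mathcal{G}$ the set of configurations in which all agents output $\varphi(x)$. By (a), all states of $D$ have output $\varphi(x)$. Since $D$ is closed, every configuration in $\Nset^D$ is stable with this output. By (b), $x'$ can reach one, although $\varphi(x')\ne\varphi(x)$. This contradiction proves the bound.

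For majority with exactly $n$ agents, let $A$ lead by one or two in $x$, and obtain $x'$ by moving two agents from $A$ to $B$. For leader election, let $x'=x$ and let $\mathcal{G}$ consist of the configurations with exactly one agent of output $1$. By (a), all states of $D$ have output $0$. So $x$ can reach a configuration from which no agent ever outputs $1$ again.
\end{proof}

Kosowski and Uzna\'nski \cite{KU18} also ask about a weaker task. Can a constant-state leaderless protocol shrink a set of marked agents to size $n^{1-\varepsilon}$ in polylogarithmic time, and keep it that small, without any risk of losing it for good? Proposition~\ref{prop-closed} with $\Gamma=V^4\theta$ shows that it cannot. For large $n$, no marked state belongs to $D$ by (a), and so all marks can disappear permanently by (b).

\section{Conclusion}
\label{sec-concl}

We have shown that computing majority in polylogarithmic time takes $\Theta(\log n)$ states if the protocol must stabilize, and $\Theta(\log\log n)$ states if it is leaderless and must only converge, with certainty, to the right answer. Neither lower bound assumes anything about the shape of stable configurations.

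One hypothesis remains in Theorem~\ref{thm-stab}: the protocol has to be correct on a range of population sizes. This covers the monotonic protocols of \cite{AAG18} and all protocols that know only $\lceil\log n\rceil$. It does not cover a protocol that is designed for one exact value of $n$ and may fail on all others. That part of the question in \cite{DES21} remains open, since our proof needs to remove agents.

We have made no attempt to optimize the constants. It would be interesting to find the exact trade-off between states and time, and to remove the logarithmic factors from Theorem~\ref{thm-stab}. For leaderless protocols of constant size they are known to be unnecessary \cite{BDS17}.

\begin{thebibliography}{99}
\small
\bibitem{AAEGR17} D.~Alistarh, J.~Aspnes, D.~Eisenstat, R.~Gelashvili, R.~L.~Rivest. Time-space trade-offs in population protocols. \emph{SODA}, 2017.
\bibitem{AAG18} D.~Alistarh, J.~Aspnes, R.~Gelashvili. Space-optimal majority in population protocols. \emph{SODA}, 2018. arXiv:1704.04947.
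\bibitem{AADFP06} D.~Angluin, J.~Aspnes, Z.~Diamadi, M.~J.~Fischer, R.~Peralta. Computation in networks of passively mobile finite-state sensors. \emph{Distributed Computing} 18(4), 2006.
\bibitem{AAE08} D.~Angluin, J.~Aspnes, D.~Eisenstat. Fast computation by population protocols with a leader. \emph{Distributed Computing} 21(3), 2008.
\bibitem{AAER07} D.~Angluin, J.~Aspnes, D.~Eisenstat, E.~Ruppert. The computational power of population protocols. \emph{Distributed Computing} 20(4), 2007.
\bibitem{BDS17} A.~Belleville, D.~Doty, D.~Soloveichik. Hardness of computing and approximating predicates and functions with leaderless population protocols. \emph{ICALP}, 2017.
\bibitem{BEFKKR21} P.~Berenbrink, R.~Els\"asser, T.~Friedetzky, D.~Kaaser, P.~Kling, T.~Radzik. Time-space trade-offs in population protocols for the majority problem. \emph{Distributed Computing} 34, 2021. arXiv:1805.04586.
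\bibitem{BEK18} M.~Blondin, J.~Esparza, A.~Ku\v{c}era. Automatic analysis of expected termination time for population protocols. \emph{CONCUR}, 2018. arXiv:1807.00331.
\bibitem{CCDS17} H.-L.~Chen, R.~Cummings, D.~Doty, D.~Soloveichik. Speed faults in computation by chemical reaction networks. \emph{Distributed Computing} 30(5), 2017.
\bibitem{Cze24} P.~Czerner. Breaking through the $\Omega(n)$-space barrier: population protocols decide double-exponential thresholds. \emph{DISC}, 2024.
\bibitem{Doty14} D.~Doty. Timing in chemical reaction networks. \emph{SODA}, 2014.
\bibitem{DEGSSU21} D.~Doty, M.~Eftekhari, L.~G\k{a}sieniec, E.~Severson, G.~Stachowiak, P.~Uzna\'nski. A time and space optimal stable population protocol solving exact majority. \emph{FOCS}, 2021. arXiv:2106.10201.
\bibitem{DES21} D.~Doty, M.~Eftekhari, E.~Severson. A stable majority population protocol using logarithmic time and states. arXiv:2012.15800.
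\bibitem{DS18} D.~Doty, D.~Soloveichik. Stable leader election in population protocols requires linear time. \emph{Distributed Computing} 31(4), 2018.
\bibitem{DV12} M.~Draief, M.~Vojnovi\'c. Convergence speed of binary interval consensus. \emph{SIAM J. Control Optim.} 50(3), 2012.
\bibitem{Esp97} J.~Esparza. Petri nets, commutative context-free grammars, and basic parallel processes. \emph{Fundamenta Informaticae} 31(1), 1997.
\bibitem{FH15} E.~Fraca, S.~Haddad. Complexity analysis of continuous Petri nets. \emph{Fundamenta Informaticae} 137(1), 2015.
\bibitem{GS18} L.~G\k{a}sieniec, G.~Stachowiak. Fast space optimal leader election in population protocols. \emph{SODA}, 2018.
\bibitem{KU18} A.~Kosowski, P.~Uzna\'nski. Population protocols are fast. arXiv:1802.06872, 2018.
\bibitem{McD89} C.~McDiarmid. On the method of bounded differences. \emph{Surveys in Combinatorics}, 1989.
\end{thebibliography}

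\appendix
\section{Remaining proofs}

\begin{proof}[Proof of Lemma~\ref{lem-ray}]
For each $k$, the inputs with all coordinates at least $k$ are connected by unit steps, and $\varphi$ is not constant on them. So there are such an input $y$ and a unit vector $z$ with $\varphi(y)\ne\varphi(y+z)$. Some $z$ and some value $i=\varphi(y)$ occur for infinitely many $k$. The set $Y=\{y:\varphi(y)=i\neq\varphi(y+z)\}$ is semilinear. Hence one of its linear components $e+\sum_j\Nset a_j$ contains points whose coordinates are all arbitrarily large. Then $a=\sum_ja_j$ is positive in every coordinate, and $Na+e\in Y$ for all $N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-regular}]
For $0\le i\le\lceil\log n\rceil$, call a step \emph{$i$-bad} if one reactant has count below $\Lambda$ and the other has count below $2^{i+1}\Lambda$. For any $b$, at most $sb$ agents are in states of count below $b$. So, whatever the current configuration, the next step is $i$-bad with probability at most
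\[
\frac{2\cdot s\Lambda\cdot2^{i+1}s\Lambda}{n(n-1)}\ \le\ \frac{8s^2\Lambda^22^i}{n^2}.
\]
Since $\theta\le n/(W\Lambda^2)$, the expected number of $i$-bad steps among the first $\theta n$ is at most $8s^22^i/W$. By Markov's inequality, there are at least $2^i$ of them with probability at most $8s^2/W$. Summing over $i$ gives at most $16s^2/64^s<1/2$. So some execution reaches a stable configuration with fewer than $2^i$ steps that are $i$-bad, for every $i$. Given $\beta$, take $i=\min\{\lfloor\log\beta\rfloor,\lceil\log n\rceil\}$. Every step counted in $(*)$ is $i$-bad, and $2^i\le\beta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-dec}]
The nonnegative real solutions of the $2s$ displayed equations form a pointed polyhedral cone that contains $g^*$. By Carath\'eodory's theorem, $g^*$ is a positive combination of at most $2+2s+2s^4\le W$ extreme rays. An extreme ray has minimal support, so it has at most $2s+1$ nonzero entries. By Cramer's rule it is spanned by an integer vector whose nonzero entries are, up to sign, minors of the coefficient matrix of order at most $2s$. The columns of $j$ and $h$ have Euclidean norm at most $w$, and all other columns have norm at most $3$. By Hadamard's inequality each entry is at most $9^sw^2$. Finally, $(2s+1)9^sw^2\le W$.
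\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-growth}]
Represent the round by $\nu$ independent choices. Each consists of an ordered pair of agents and a random number that selects the transition. Fix $q\in D^+$.

If $q\in D$, let $X$ count the agents that start in $q$ and are never selected. Then $\mathbb{E}X\ge\alpha n(1-2\nu/n)\ge2\alpha^3n$.

Otherwise $q$ is a product of a transition $\tau$ with reactants $p,p'\in D$. Let $X$ count the steps that select agents starting in $p$ and $p'$, choose $\tau$, and share no agent with any other step of the round. A step selects such a pair with probability at least $\alpha^2/2$, and then chooses $\tau$ with probability at least $1/s^2$. It shares no agent with another step with probability at least $1-4\nu/n\ge1/2$. Hence $\mathbb{E}X\ge\alpha^2n/(64s^2)\ge2\alpha^3n$, as $\alpha\le1/V\le1/(128s^2)$.

In both cases the final count of $q$ is at least $X$, and changing one choice changes $X$ by at most $3$. By the bounded differences inequality \cite{McD89},
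\[
\mathbb{P}[X<\alpha^3n]\ \le\ \exp\bigl(-2\alpha^6n^2/(9\nu)\bigr)\ \le\ \exp(-\alpha^6n)\ \le\ \exp(-n^{1/3}).
\]
A union bound over $q$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-fire}]
Give the $k$-th copy of each transition $\tau$ the label $k/\rho(\tau)$, and fire the copies in order of their labels. Just before a copy with label $\gamma$ is fired, the number of firings of every $\tau$ differs from $\gamma\rho(\tau)$ by at most one. So every count differs from its value in $(1-\gamma)c+\gamma(c+M\rho)$ by at most $2|T|\le2s^4$. Every count is therefore at least $2$, and the copy is enabled.
\end{proof}

\end{document}
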